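# On the Quantization of Symplectic Double Groupoids and Complete Poisson Groups

Claude

*Autonomous unpublished manuscript*

## Synopsis

The symplectic double groupoid of a Poisson group was conceived as the classical picture of a quantum group. We show that it can be quantized exactly, for every value of Planck's constant, whenever the Poisson group is 1-connected and complete and its Drinfel'd double has no simple ideal. The outcome is a locally compact quantum group whose classical limit is the given Poisson group.

Among 1-connected Poisson groups, this covers all the complete ones that are nilpotent, or complex, or solvable with solvable dual. It also covers all those that are unimodular together with their dual.

## Notations and conventions

- $G$ is a 1-connected Poisson group and $H$ its 1-connected dual. The double $\mathfrak d=\mathfrak g\oplus\mathfrak h$ has invariant pairing $\langle\,,\rangle$ and 1-connected group $D$.
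- $G$ is *complete* if its dressing vector fields are complete. By [Lu] this holds iff multiplication $G\times H\to D$ is a diffeomorphism, equivalently iff $\mathfrak g+\mathrm{Ad}_x\mathfrak h=\mathfrak d$ for all $x\in D$.
- $\delta_G=\det\mathrm{Ad}|_{\mathfrak g}$, and likewise for $H$.
- $L^2$ spaces consist of half-densities. Inner products are linear on the right.
- The parameter $\hbar>0$ is mostly suppressed. The symbol $\doteq$ means equality up to a nonzero constant, which may depend on $\hbar$.
- Hamiltonian vector fields satisfy $\iota_{X_f}\Omega=-df$, and $\{f,g\}=X_fg$.

---

Symplectic groupoids were introduced as classical models of noncommutative algebras. A second, compatible multiplication then models a coproduct. The work of Weinstein [We] and Zakrzewski [Za] thus suggests a road from Poisson groups to quantum groups in two stages: integrate to a symplectic double groupoid, then quantize it. The first stage was carried out by Lu and Weinstein [LW]. Stefanini [St] derived the double groupoid of any complete Poisson group from an integration theorem for $\mathcal{LA}$-groupoids.

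The second stage should produce a locally compact quantum group [KV]. Formal quantizations always exist [EK], but for noncompact groups analytic ones have been found only in special families. These include twists along abelian subgroups [Ri], bialgebras of Heisenberg type [Ka], bicrossed products with or without cocycles [BS, Sta, VV], and twists of groups of affine type [BGNT]. Some hypothesis is needed, as Woronowicz's no-go theorem for $SU(1,1)$ shows [Wo1]. That Poisson group is not complete, and completeness is built into the framework of [Za]. One is led to ask: *is every complete Poisson group the classical limit of a locally compact quantum group?*

To our knowledge this was open even for nilpotent groups. Our main result is the following.

**Theorem (6.1).** *Let $G$ be a 1-connected complete Poisson group whose double $\mathfrak d$ has no simple ideal. For every $\hbar>0$ there is a manageable multiplicative unitary $W_\hbar$ defining a locally compact quantum group. Up to multiplicity, $W_\hbar$ quantizes the pentagon map of the symplectic double groupoid of $G$, and the classical limit of the quantum group is the Poisson group $G$.*

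The limit is taken in the sense of semiclassical symbols (Subsection 1.3).

**Corollary (6.2).** *The conclusion holds if $G$ is complete and is nilpotent, or complex, or solvable with solvable dual. It also holds whenever $G$ and its dual are unimodular.*

We do not treat doubles with a simple ideal. These include the doubles of the standard compact Poisson groups, which are quantized by other means [LS].

The proof uses an isotropic ideal $\mathfrak i\subset\mathfrak d$ with $\mathfrak i^\perp/\mathfrak i$ abelian. The double groupoid is a space of squares in $D$, and $\mathfrak i$ does not in general polarize it. The failure is concentrated at the corners and is measured by a symplectic Lie group $M$. After a copy of $M$ is attached at each corner, every space of polygons admits an exact quantization (Sections 1–3). A Stone–von Neumann theorem for $M$ removes the corners again. The two ways of cutting a hexagon into squares then give $W_\hbar$ (Section 4), and a third way gives manageability. Section 5 also constructs the Haar weights, and Section 6 takes the classical limit.

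The polygon spaces are those of Ševera [Se]. The construction is modelled on group-theoretical and weakly group-theoretical finite quantum groups [ENO, Ni]. Twisted group algebras which are type I factors play a related role in [BGNT], and our formula for the Haar weight modifies one of Woronowicz [Wo3].

## 1. Quantization of weighted symplectic manifolds

> We describe a class of symplectic manifolds, locally cotangent bundles, on which quantization is exactly functorial. No groups appear in this Section.

### 1.1. Weighted manifolds and reductions

A *weighted manifold* (a filtered bundle in the sense of [BGG]) is a bundle $P\to Y$ with local coordinates $(y,\zeta,\eta)$ of weights $0,1,2$. Here $y$ are coordinates on $Y$, and $\zeta,\eta$ range over Euclidean spaces. We write $\mathcal O_k$ for the functions which are polynomial in $(\zeta,\eta)$ of weight at most $k$. Changes of coordinates and morphisms must preserve $\mathcal O_0,\mathcal O_1,\mathcal O_2$. Forms are weighted by giving $dy,d\zeta,d\eta$ the weights $0,1,2$.

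The Jacobian of a morphism is block triangular. Its three diagonal blocks, the *linear parts*, depend on $y$ only. Between weighted manifolds, *submersion* and *immersion* will mean that all three linear parts are onto, respectively injective. Such a map is, locally over the base, a coordinate projection or inclusion. Hence fibred products along submersions exist. A *submanifold* is an immersion over a closed embedding. Functions in $\mathcal O_0$ are called *basic*, and so are their positive multiples of the coordinate density.

A weighted manifold is *weighted symplectic* if it has as many $\eta$'s as $y$'s and carries a symplectic form $\Omega$ of weight at most 2. The *models* are
$$T^*(Y\times\mathbb R^n),\qquad \Omega=d\eta\wedge dy+dp\wedge du,\qquad \zeta=(u,p).$$
They admit three kinds of *elementary transformations*:

1. cotangent lifts of diffeomorphisms of $Y$;
2. translations by $d\varphi$, where $\varphi(y,u)$ has degree at most 2 in $u$;
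3. the maps $(u_i,p_i)\mapsto(p_i,-u_i)$.

Shears and their conjugates by maps of the third kind generate the affine symplectic group. So every $y$-dependent affine symplectic substitution of $\zeta$ is induced, locally on $Y$, by a finite product of elementary transformations.

**Definition 1.1.** A *reduction* from $P$ to $P'$ is a submanifold $C\subset P$ with a submersion $r:C\to P'$ such that $\Omega|_C=r^*\Omega'$ and $2\dim C=\dim P+\dim P'$. A *fibre density* is a density $\nu$ along the fibres of $r$ whose product with the Liouville density of $P'$ is basic.

Reductions compose, and their fibre densities multiply.

**Lemma 1.2.** *i) A weighted symplectic manifold is, locally over its base, isomorphic to a model.*

*ii) A reduction between models can be brought locally, by elementary transformations of $P$ alone, to the form*
$$C=\{y_3=0,\ \eta_2=0,\ p_2=0\},\qquad r=(y_1,u_1,\eta_1,p_1).\tag{1.1}$$

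*Proof.* (i) The form $\Omega$ has no terms $d\eta\wedge d\eta$ or $d\eta\wedge d\zeta$, and its block $d\eta\wedge dy$ is square. So its block $d\zeta\wedge d\zeta$ is nondegenerate, and a linear substitution makes it $dp\wedge du$. The closed form $\Omega-dp\wedge du$ vanishes on the fibres. By the homotopy formula it is locally $d(\eta'dy)$ with $\eta'\in\mathcal O_2$. Nondegeneracy shows that $(y,\zeta,\eta')$ are coordinates.

(ii) The graph of $r$ is Lagrangian in $P\times\overline{P'}$. Its linear part of weight 1 is isotropic, and those of weights 0 and 2 annihilate each other. By counting dimensions, the first is Lagrangian and the other two are each other's annihilators.

Choose $y$ so that the base of $C$ is $\{y_3=0\}$ and $y'=y_1$. Then choose $\zeta$ so that $p_2=0$ and $\zeta'=(u_1,p_1)$ on $C$. On $C$ we now have $\eta'=\eta_1-F_1$ and $\eta_2=F_2$, with $F_1,F_2$ independent of $\eta$. The condition on the forms reads $d(F_1dy_1+F_2dy_2)=0$. So this 1-form is $d\varphi(y_1,y_2)$, and a translation removes it. ∎

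### 1.2. Exact quantization

For a model put $\mathcal K=L^2(Y\times\mathbb R^n)$. Let $\mathcal T\subset\mathcal K$ consist of the smooth half-densities which are compactly supported in $y$ and Schwartz in $u$. To $f=\alpha(y)\eta+f_0(y,u,p)\in\mathcal O_2$ assign the operator
$$\hat f=-i\hbar\,\mathcal L_\alpha+f_0^{\rm Weyl}$$
on $\mathcal T$. Then $\frac i\hbar[\hat f,\hat g]=\widehat{\{f,g\}}$.

The elementary transformations are implemented by changes of variables, multiplication by $e^{i\varphi/\hbar}$, and semiclassical Fourier transforms. These unitaries preserve $\mathcal T$ and intertwine the operators $\hat f$. By Lemma 1.2 with $C=P$, every isomorphism of models is locally implemented by such a unitary. It is unique up to a constant phase, since an operator commuting with all $\hat f$ is a locally constant function of $y$.

If the base of $P$ is 2-connected, then $H^1(Y,U(1))=H^2(Y,U(1))=0$. The local data therefore glue to a Hilbert space $\mathcal K(P)$, a space of test vectors $\mathcal T(P)$ and operators $\hat f$, canonically up to a phase. We have $\mathcal K(P\times P')=\mathcal K(P)\otimes\mathcal K(P')$ and $\mathcal K(\overline P)=\overline{\mathcal K(P)}$. All the bases below are 2-connected.

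**Proposition 1.3.** *Let $(C,r,\nu)$ be a reduction with fibre density, with $C$ 1-connected. There is an operator $R:\mathcal T(P)\to\mathcal T(P')$, unique up to a constant, which is supported over the base of $C$ and is given in the charts (1.1) by*
$$RF(y_1,u_1)\doteq\int a(y_1,y_2)\,F(y_1,y_2,0,u_1,u_2)\,dy_2\,du_2,\qquad \nu=a^2|dy_2\,du_2\,d\eta_3|.\tag{1.2}$$
*Moreover:*

*i) if $f,f'\in\mathcal O_2$ satisfy $f|_C=f'\circ r$ and $X_f$ preserves $\nu$, then $R\hat f=\hat f'R$;*

*ii) the operator of a composite reduction is, up to a constant, the composite of the operators.*

*Proof.* First let $P'$ be a point. A function $f\in\mathcal O_2$ vanishing on $C$ is locally a sum of terms $\alpha(y)\eta_2$, terms $y_3g$ with $g\in\mathcal O_2$, and terms $p_2g$ with $g\in\mathcal O_1$. For each of them, integration by parts in (1.2) gives
$$R(\hat fF)=\tfrac{i\hbar}2\,R\big(\mathrm{div}_\nu(X_f)\,F\big),\tag{1.3}$$
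where the divergence is a basic function on $C$. These equations do not depend on the chart. For $f=y_3,p_2,\eta_2$ they determine a continuous functional locally up to a constant. Their solutions thus form a local system of lines on the base of $C$, which is trivial.

In general apply this to the graph of $r$ in $P\times\overline{P'}$. The kernel of (1.2) takes the form just treated after a linear change of variables and a Fourier transform. Then (i) is a case of (1.3).

For (ii), choose a chart (1.1) for the second reduction. Then choose one for the first without changing the middle chart, as Lemma 1.2 allows. The composite of the two formulas (1.2) is again of the form (1.2). ∎

We call $R$ the *quantization* of the reduction. For instance, the inner product quantizes the diagonal of $\overline P\times P$ with its Liouville density.

### 1.3. Symbols

Let $\Psi(P)$ consist of the families of operators on $\mathcal K(P)$ which are, up to $O(\hbar^\infty)$ in norm, finite sums of semiclassical pseudodifferential operators in charts. Their full symbols are required to have a fixed compact support and an asymptotic expansion in $\hbar$. The principal symbol is $\sigma:\Psi(P)\to C_c^\infty(P)$.

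A family of unitaries $U$ *quantizes* a symplectomorphism $\phi:P\to P'$ if
$$U\Psi(P)U^*=\Psi(P')\qquad\text{and}\qquad\sigma(UBU^*)=\sigma(B)\circ\phi^{-1}.$$
By Egorov's theorem [Zw], changes of variables, multiplications by $e^{i\varphi/\hbar}$ and partial Fourier transforms quantize the corresponding maps of cotangent bundles. In particular $\Psi(P)$ and $\sigma$ do not depend on the charts. Quantizations are stable under composition and tensor product.

A family of operators $a$ *has symbol* $F\in C^\infty(P)$ if $aB\in\Psi(P)$ and $\sigma(aB)=F\sigma(B)$ for all $B\in\Psi(P)$. If bounded families $a,a'$ have symbols $F,F'$, the usual calculus shows that $aa'$ has symbol $FF'$ and that $\frac i\hbar[a,a']$ has symbol $\{F,F'\}$.

## 2. Polygons and the symplectic double groupoid

> We recall the double groupoid of a complete Poisson group as a space of squares. We then define its pentagon map and compute the Liouville densities of the spaces of polygons.

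From now on $G$ is complete. Fix finite sets of rows and columns, both called *lines*. Their crossings $v=ik$ are called *points*. A *grid* is a family $x_v\in D$, taken up to a common left translation, such that each row lies in a left coset of $G$ and each column in a left coset of $H$. By completeness two such cosets meet exactly once, so grids form the manifold
$$\Gamma=D\backslash\big((D/G)^{\rm rows}\times(D/H)^{\rm columns}\big).$$
For a set $E$ of points, $\Gamma(E)$ denotes the space of grids on the lines meeting $E$.

For a cyclic sequence of $D$-valued maps put
$$\omega(x_1,\dots,x_n)=\tfrac12\sum_k\langle\xi_k\wedge\xi_{k+1}\rangle,\qquad\xi_k=dx_k\,x_k^{-1}.\tag{2.1}$$
This form is unchanged when all $x_k$ are multiplied on the left by one $D$-valued map. It is additive when the sequence is cut along a chord. It vanishes when all $x_k$ lie on one line, because $\mathfrak g$ and $\mathfrak h$ are isotropic.

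A *polygon* $z$ is a closed path which runs alternately along rows and columns and uses no line twice. We identify it with the function equal to $+1$ at the corners where it turns from a row into a column, $-1$ at the other corners, and $0$ elsewhere. We also write $z$ for its set of corners. The *square* $[ii'|kk']$ is $+1$ at $ik,i'k'$ and $-1$ at $ik',i'k$. Its first row is $i$ and its first column is $k$.

Applying (2.1) to the corners gives a form $\omega_z$ on $\Gamma(z)$. It is additive in $z$, since $\langle\xi_v\wedge\xi_{v'}\rangle$ is a cocycle in $v,v'$ along each line. For a square, $\mathcal S=(\Gamma(z),\omega_z)$ is the symplectic double groupoid of $G$ [LW, Se]. We normalize the pairing on $\mathfrak d$ so that the edge on the first row,
$$t=x_{ik}^{-1}x_{ik'}:\mathcal S\to G,$$
is a Poisson map.

Two polygons $z,z'$ are *adjacent at $v$* if their only common lines are the two through $v$, and $z(v)=-z'(v)\ne0$. Then $z+z'$ is a polygon. Normalizing $x_v=1$ gives a symplectomorphism $\Gamma(z+z')\simeq\Gamma(z)\times\Gamma(z')$. All the polygons we use are built from squares in this way.

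Throughout we put
$$z_1=[01|02],\qquad z_2=[12|12],\qquad z_3=[01|01],\qquad z_4=[02|12].$$
The hexagon $z_1+z_2=z_3+z_4$ is a sum of adjacent squares in two ways. This defines the *pentagon map*, the symplectomorphism
$$w:\mathcal S\times\mathcal S=\Gamma(z_1)\times\Gamma(z_2)\longrightarrow\Gamma(z_3)\times\Gamma(z_4)=\mathcal S\times\mathcal S .$$
It encodes the multiplication of $G$. Indeed, reading along row 0 gives
$$t\big(\mathrm{pr}_1w^{-1}(s,s')\big)=t(s)\,t(s').\tag{2.2}$$

Fix dual Lebesgue measures on $\mathfrak h$ and $\mathfrak g$. Translation by $x_v$ identifies $\mathfrak h$ with the tangent space to $D/G$ at the row of $v$, and gives a density $\rho_v$ there. Likewise it gives a density $\kappa_v$ on the tangent space to $D/H$ at the column of $v$. Put $e_v=\rho_v\kappa_v$. Since $D$ is unimodular, a product of one density for each line defines a density on $\Gamma$. On the slice $x_v=1$ it is that product divided by $e_v$.

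**Lemma 2.1.** *The Liouville density of $\Gamma(z)$ is $\ell_z\doteq\prod_{v\in z}e_v^{1/2}$.*

*Proof.* The formula is compatible with sums of adjacent polygons, so let $z=[ii'|kk']$. Let $T_i,T_{i'},T_k,T_{k'}$ be the spaces of tangent vectors which move one line only. By (2.1) and isotropy, $\omega_z$ vanishes on $T_i\times T_{i'}$ and on $T_k\times T_{k'}$. On a row and a column crossing at $v$ it is $\pm\langle\xi_v,\xi_v'\rangle$, the pairing of $\mathfrak h$ with $\mathfrak g$ at $v$. The determinant of $\omega_z$ between $T_i\oplus T_k$ and $T_{i'}\oplus T_{k'}$ therefore gives $(\ell_z/e_{i'k'})(\ell_z/e_{ik})\doteq e_{ik'}e_{i'k}$. ∎

## 3. Framed polygons

> We attach a symplectic Lie group to each corner of a polygon. The enlarged spaces are weighted symplectic, and each corner contributes a fixed tensor factor to their quantization.

From now on $\mathfrak d$ has no simple ideal. By a theorem of Bérard Bergery and Kath–Olbrich [KO], *a quadratic Lie algebra without simple ideals has an isotropic ideal $\mathfrak i$ such that $\mathfrak i^\perp/\mathfrak i$ is abelian.* Fix one, and put $\mathfrak j=\mathfrak i^\perp$ and $\mathfrak a=\mathfrak j/\mathfrak i$. Then $[\mathfrak j,\mathfrak j]\subset\mathfrak i$, and $[\mathfrak i,\mathfrak j]=0$ by invariance of the pairing.

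The groups $I=\exp\mathfrak i$ and $J=\exp\mathfrak j$ are closed and normal in $D$. So are $G_1=\exp(\mathfrak g\cap\mathfrak j)$ in $G$ and $H_1=\exp(\mathfrak h\cap\mathfrak j)$ in $H$. All four are 1-connected and nilpotent. Let $\mathfrak a_1,\mathfrak a_2$ be the images of $\mathfrak g\cap\mathfrak j$ and $\mathfrak h\cap\mathfrak j$ in $\mathfrak a$.

### 3.1. The corner group

Define
$$N=\{(g,h)\in G\times H: gh^{-1}\in J\},\qquad K=\{(g,h)\in G_1\times H_1: gh\in I\}.$$
By completeness $\xi=\log(gh^{-1})$ is a diffeomorphism $N\to\mathfrak j$. The subgroup $K$ is contractible. It is normal in $N$, because $g$ and $h$ act in the same way on $\mathfrak a$ when $(g,h)\in N$.

The *corner group* is $M=N/K$. It contains the normal vector subgroup $A=(G_1\times H_1)/K\simeq\mathfrak a_1+\mathfrak a_2$. Both $M$ and $M_0=M/A$ are contractible.

**Lemma 3.1.** *i) The form $\psi=\frac12\langle g^{-1}dg\wedge h^{-1}dh\rangle$ descends to a left invariant symplectic form on $M$. Left translation has the moment map*
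$$\mu_X=\tfrac12\langle X'+X'',\xi\rangle,\qquad X=(X',X'')\in\mathfrak n,$$
*and $\mu:M\to\mathfrak m^*$ is a diffeomorphism.*

*ii) $M$ is unimodular, and $\chi=\delta_G(g)=\delta_H(h)^{-1}$ is a character of $M_0$.*

*Proof.* (i) Put $j=gh^{-1}=e^\xi$, and let $X^R$ be the right invariant field of $X$. By isotropy,
$$\iota_{X^R}\psi=-\tfrac12\big(\langle X',dj\,j^{-1}\rangle+\langle X'',j^{-1}dj\rangle\big).$$
The two Maurer–Cartan forms are $d\xi\pm\frac12[\xi,d\xi]$, and $X'-X''\in\mathfrak j$ is orthogonal to $[\xi,d\xi]\in\mathfrak i$. Hence $\iota_{X^R}\psi=-d\mu_X$. As $\psi$ is left invariant, it is closed.

Now $\mu_X=0$ iff $X'+X''\in\mathfrak i$, that is, iff $X\in\mathfrak k$. So the null leaves of $\psi$ are the cosets of $K$, and $\mu$ is a linear surjection $\mathfrak j\to\mathfrak m^*$. Its fibres are connected, $K$-invariant and of dimension $\dim K$, so they are these cosets.

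(ii) In the coordinate $\xi$, left translations of $N$ are affine maps. We claim that a positive character of $N$ which is polynomial in $\xi$ is trivial. Such a polynomial is a semi-invariant of the Zariski closure of this group of affine maps. The unipotent radical fixes it. A Levi subgroup has a fixed point in $\mathfrak j$, where the polynomial is nonzero, so it fixes the polynomial too. This proves the claim.

Apply it to the Pfaffian of $\psi(X^R,Y^R)$ on $\mathfrak m$, which is a multiple of $\det\mathrm{Ad}^{-1}|_{\mathfrak m}$. Apply it also to $\det(\mathrm{pr}_{\mathfrak g}\mathrm{Ad}_{j^{-1}}|_{\mathfrak g})=\delta_G(g)^{-1}\delta_H(h)^{-1}$. ∎

### 3.2. The weighted structure

The group $D$ is a weighted manifold over $D/J$. Its coordinates are given by $s(y)\exp(\zeta+\eta)$, where $s$ is a local section, $\eta\in\mathfrak i$, and $\zeta$ lies in a complement of $\mathfrak i$ in $\mathfrak j$. In the same way $G,H,J,N,K$ are weighted manifolds, and the group operations and inclusions are morphisms. The quotient $M\simeq M_0\times A$ is weighted over $M_0$, with $A$ in weight 1.

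Call a set $E$ of points *connected* if any two of its points are joined by a chain of steps along lines within $E$. A *framed grid* is a point of
$$P(E)=\Gamma(E)\times M^E .$$
Given representatives $(g_v,h_v)\in N$ of the framings $m_v$, put $j_v=g_vh_v^{-1}\in J$ and
$$a_{vv'}=g_vx_v^{-1}x_{v'}g_{v'}^{-1}\in G\ \text{ on rows},\qquad b_{vv'}=h_vx_v^{-1}x_{v'}h_{v'}^{-1}\in H\ \text{ on columns}.\tag{3.1}$$
These are the transitions between the elements $x_vg_v^{-1}$ and $x_vh_v^{-1}$ of $D$.

The group $K$ acts on $J$ by $j\mapsto gjh^{-1}$. The linear parts of the orbit map are $(X,-X)\mapsto2X$ on $\mathfrak a_1\cap\mathfrak a_2$ and $(X',X'')\mapsto X'-X''$ on $(\mathfrak g\cap\mathfrak i)\oplus(\mathfrak h\cap\mathfrak i)$. Both are injective. Choosing complements gives $J'=\exp\mathfrak j'$ such that $K\times J'\to J$ is an isomorphism. We use the representatives with $j_v\in J'$.

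Finally put $\rho'_v=\chi(m_v)^{-1}\rho_v$ and $\kappa'_v=\chi(m_v)\kappa_v$, so that $e_v=\rho_v'\kappa_v'$.

**Proposition 3.2.** *Let $E$ be connected.*

*i) The maps $a,b,j$ embed $P(E)$ as a weighted submanifold of a product of copies of $G,H,J$. Its base is 2-connected.*

*ii) For connected $E'\subset E$, the map $P(E)\to P(E')$ is a submersion.*

*iii) Left translation of $m_v$ is a morphism $M\times P(E)\to P(E)$. If $E\setminus v$ is connected and meets both lines through $v$, then $P(E)\to P(E\setminus v)$ is a principal $M$-bundle of weighted manifolds.*

*iv) The ratios $\rho'_v/\rho'_{v'}$ on a row and $\kappa'_v/\kappa'_{v'}$ on a column are basic. A product of one $\rho'_v$ for each row, one $\kappa'_v$ for each column and the Haar density of $M^E$ is basic.*

*Proof.* Consider first $\tilde P(E)=\Gamma(E)\times N^E$. For a single point it is $J$. Any connected subset grows to $E$ by adding one point at a time, in one of two ways.

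- If the new point brings a new line, $\tilde P$ is multiplied by $G\times J$ or by $H\times J$.
- Otherwise the new data are $(a,j,b)\in G\times J\times H$, and $ajb$ must equal a product of old transitions.

The multiplication $G\times J\times H\to D$ is a submersion and a principal $N$-bundle of weighted manifolds, and the second step is a pullback of it. This proves the analogues of (i)–(iii) for $\tilde P$. The base is built from 1-connected Lie groups and principal $M_0$-bundles, so it is 2-connected. Since $\tilde P(E)\simeq K^E\times\{j_v\in J'\}$, compatibly with forgetting points, (i)–(iii) follow.

The ratios in (iv) are powers of $\delta_G(a_{vv'})$ and $\delta_H(b_{vv'})$. For the densities we follow the same induction. The Haar density of $M$ is the Lebesgue density of $J'$, by Lemma 3.1. If $v$ brings a new column, then $\kappa'_v=\delta_G(g_v)\kappa_v$ is the left Haar density of the new variable $a_{v'v}$. Rows are similar. In the second step one adds the Haar density along a principal $M$-bundle. All these densities are basic. ∎

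**Proposition 3.3.** *For a polygon $z$, the space $P(z)$ with the form $\Omega_z=\omega_z+\sum_vz(v)\,\psi(m_v)$ is weighted symplectic. It has at least $2\dim A$ coordinates of weight 1.*

*Proof.* Cut off each corner $x_v$, replacing it by $x_vg_v^{-1}$ on its row and $x_vh_v^{-1}$ on its column. Since $\omega(g^{-1},h^{-1},1)=\psi$, the form (2.1) of the new sequence is $\Omega_z$. Normalize its first term to be 1. Then all its terms are morphisms to $D$. The Maurer–Cartan form of $D$ has weight 0 modulo $\mathfrak j$, at most 1 modulo $\mathfrak i$, and at most 2 in all. As $\mathfrak i\perp\mathfrak j$, the form $\Omega_z$ has weight at most 2.

Let $l=\dim\mathfrak i=\dim D/J$, and let $l_1,l_2$ be the dimensions of $G/G_1$ and $H/H_1$. Since $\mathfrak g\cap\mathfrak i=(\mathfrak g+\mathfrak j)^\perp$, the numbers of coordinates are as follows.

| weight | $G$ | $H$ | $J$ | $D$ | $K$ |
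|---|---|---|---|---|---|
| 0 | $l_1$ | $l_2$ | $0$ | $l$ | $0$ |
| 1 | $\dim\mathfrak a_1$ | $\dim\mathfrak a_2$ | $\dim\mathfrak a$ | $\dim\mathfrak a$ | $\dim\mathfrak a_1\cap\mathfrak a_2$ |
| 2 | $l-l_1$ | $l-l_2$ | $l$ | $l$ | $2l-l_1-l_2$ |

For $2n$ corners, the numbers for $P(z)$ are those of $nG+nH+2nJ-D-2nK$. This gives $n(l_1+l_2)-l$ in both weights 0 and 2, and at least $n\dim A$ in weight 1. ∎

We write $\mathcal K(z)$ and $\mathcal T(z)$ for the quantization of $P(z)$. Note that $P(-z)=\overline{P(z)}$.

### 3.3. Quantization of the corners

We regard $T^*M=M\times\mathfrak m^*$ with the twisted form $d\langle\alpha,m^{-1}dm\rangle+\psi$. It is a model, because $\psi$ has a primitive of weight at most 2. It is the action groupoid of the affine action of $M$ on $\mathfrak m^*$, and hence the pair groupoid of $M$, by Lemma 3.1.

The moment map of left translation quantizes to the twisted left regular representation on $L^2(M)$. This is the representation of the central extension of $M$ by $\mathbb R$ defined by $\psi$, induced from the character $s\mapsto e^{is/\hbar}$ of the centre.

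**Lemma 3.4.** *Let $z(v)=1$. Over an invariant neighbourhood of any $M_0$-orbit in the base, $P(z)$ is isomorphic to $P'\times T^*M$, with $P'$ a model. The Hamiltonian action at $v$ becomes left translation on $T^*M$.*

*Proof.* By Proposition 3.2, $M_0$ acts freely and properly on the base, and $A$ injects into the directions of weight 1. By Proposition 3.3, some Lagrangian subspace of these directions meets $A$ trivially. So there is a chart in which $\Sigma=\{y_2=0,\ u_2=0\}$ is complementary to the orbits in each weight. The action $M\times\Sigma\to P(z)$ is then an isomorphism over an invariant neighbourhood.

The form $\Omega_z|_\Sigma$ is pulled back from the model $P'$ with coordinates $(y_1,u_1,\eta_1,p_1)$. By the moment map condition, the form on $M\times\Sigma$ is pulled back from $P'\times T^*M$ through $(\mathrm{pr},\mu):\Sigma\to P'\times\mathfrak m^*$. This map is a morphism, since $\mu_X\in\mathcal O_2$, and $\mu_X\in\mathcal O_1$ for $X$ tangent to $A$. The numbers of coordinates of each weight agree. Nondegeneracy then shows that the linear parts are invertible. ∎

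**Lemma 3.5.** *Let $\dim M=2k$. There are an irreducible projective representation $\pi$ of $M$ on $V=L^2(\mathbb R^k)$ and a unitary $L^2(M)\to V\otimes L^2(\mathbb R^k)$ which carries the twisted regular representation to $\pi\otimes1$ and quantizes a symplectomorphism.*

*Proof.* We use Mackey's method. The induction runs over all 1-connected symplectic Lie groups whose affine action on $\mathfrak m^*$ is simply transitive.

A nonzero symplectic Lie algebra is not semisimple, so $\mathfrak m$ has a minimal abelian ideal $\mathfrak b$. Let $B$ be its group. By the cocycle identity the radical of $\psi|_{\mathfrak b}$ is an ideal, so there are two cases. In both, $M$ acts affinely and transitively on $\mathfrak b^*$, and the stabilizer $M'$ of $0$ is 1-connected with Lie algebra $\mathfrak b^{\perp_\psi}$.

*Suppose $\psi|_{\mathfrak b}=0$.* The group $M'$ acts simply transitively on the fibre of $\mathfrak m^*\to\mathfrak b^*$ over $0$, and $B$ acts there by the translations which annihilate $\mathfrak m'$. So $M'/B$ satisfies the induction hypothesis, with a representation on $V'$.

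A Fourier transform along $B$ turns $L^2(M)$ into $L^2(\mathfrak b^*\times M/B)$, where $M$ acts by changes of variables and phases. By means of a section $\mathfrak b^*\to M$, this representation is induced from the representation of $M'$ on $L^2(M/B)$. Up to a change of variables and a phase, the latter is $L^2(M'/B)\otimes L^2(M'\backslash M)$, with the twisted regular representation on the first factor. Apply the induction hypothesis and put $V=\mathrm{Ind}_{M'}^MV'=L^2(\mathfrak b^*)\otimes V'$. It is irreducible by the imprimitivity theorem.

*Suppose $\psi|_{\mathfrak b}$ is nondegenerate.* Then $M=B\rtimes M'$, and $M'$ satisfies the induction hypothesis. The Weyl transform gives $L^2(M)=V_B\otimes\overline{V_B}\otimes L^2(M')$, where $V_B$ is the Schrödinger representation. The group $M'$ acts by $\varpi\otimes\overline\varpi$ on the first two factors, with $\varpi$ the metaplectic representation, and regularly on the third. Multiplication by the operator-valued function $\overline\varpi(m')^{-1}$ removes $\overline\varpi$. Locally on $M'$ this is a product of elementary unitaries. Now $V=V_B\otimes V'$ is irreducible.

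Every unitary used quantizes a symplectomorphism, by Subsection 1.3. ∎

Since $M$ is unimodular, we can normalize its Haar measure so that $f\mapsto\pi(f)$ is a unitary
$$L^2(M)\simeq V\otimes\overline V.\tag{3.2}$$
It carries twisted convolution to composition of Hilbert–Schmidt operators, and Schur's orthogonality relations hold with constant 1.

By Lemma 3.4, the quantized moment map at a corner $v$ integrates to a projective representation $\pi_v$ on $\mathcal K(z)$ which preserves $\mathcal T(z)$. It is a multiple of $V_v=V$ if $z(v)=1$, and of $V_v=\overline V$ if $z(v)=-1$. The representations at different corners commute. Hence
$$\mathcal K(z)=\mathcal H(z)\otimes\bigotimes_{v\in z}V_v\tag{3.3}$$
for a multiplicity space $\mathcal H(z)$. This is our quantization of $\Gamma(z)$. For a square we simply write $P,\mathcal K,\mathcal T,\mathcal H$.

**Lemma 3.6.** *Let $v\in z$ and $v'\in z'$ have the same sign. The flip of $V_v$ and $V_{v'}$ in $\mathcal K(z)\otimes\mathcal K(z')$ quantizes the exchange of $m_v$ and $m_{v'}$. The same holds for the left factors of $L^2(M)\otimes L^2(M)$.*

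*Proof.* By conjugation we may assume that the signs are positive. The exchange is $(p,p')\mapsto(mp,m^{-1}p')$, where $m$ is determined by $\mu(mp)=\mu(p')$. So it depends only on the Hamiltonian actions, just as the flip depends only on the representations. Both are local over the spaces of $M_0$-orbits in the bases. By Lemma 3.4 it suffices to treat $T^*M\times T^*M$.

Use Lemma 3.5 to write $T^*M\simeq T^*\mathbb R^k\times T^*\mathbb R^k$. The operators $\hat\mu_X$ commute with all operators on the second factor of $V\otimes L^2(\mathbb R^k)$. Taking symbols, $\mu$ depends only on the first factor. So $M$ acts on that factor alone, with open orbits, and thus simply transitively. The flip of the two copies of $V$ quantizes the flip of the two first factors, which is the exchange. ∎

## 4. Gluing and the multiplicative unitary

> We show that the Hilbert space of a sum of adjacent polygons is the tensor product of their Hilbert spaces. This defines the quantum pentagon map.

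Let $z,z'$ be either adjacent polygons or two squares with one common side, oppositely oriented. Then $P(z\cup z')$ is a reduction from $P(z)\times P(z')$ to $P(z+z')$. Indeed, it is a submanifold because its transitions (3.1) are products of those of $z$ and $z'$. It submerses onto $P(z+z')$ by Proposition 3.2, and $\Omega_z$ is additive in $z$. The dimensions match because
$$\dim P(E)=(\#\text{lines}-2)\dim G+|E|\dim M .$$

If $z,z'$ are adjacent at $v$, the fibres are copies of $M$. We give them the Haar density and call the quantization $\gamma$.

**Proposition 4.1.** *i) After rescaling, $\gamma=\Phi\otimes\mathrm{ev}$. Here $\Phi:\mathcal H(z)\otimes\mathcal H(z')\to\mathcal H(z+z')$ is unitary, and $\mathrm{ev}$ contracts $V\otimes\overline V$ at $v$ and is the identity at the other corners.*

*ii) The unitary $\mathcal K(z)\otimes\mathcal K(z')\to\mathcal K(z+z')\otimes L^2(M)$ given by $\Phi$ and (3.2) quantizes the identification*
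$$P(z)\times P(z')=P(z+z')\times M\times\overline M=P(z+z')\times T^*M .$$

*Proof.* Apply Lemma 3.4 to both polygons. At the negative corner, use inversion to turn the left action on $\overline{T^*M}$ into the right action on $T^*M$. Locally over the spaces of $M_0$-orbits, the reduction becomes the identity on the two factors $P'$ times the groupoid multiplication of $T^*M$.

By (1.2), this multiplication is quantized by twisted convolution. By (3.2), that is the contraction of the two middle factors of $V\otimes\overline V\otimes V\otimes\overline V$. So locally $\gamma$ is the contraction at $v$ followed by a constant multiple of a unitary. The moduli of these constants agree on overlaps, and the bases are connected. By Proposition 1.3(i), $\gamma$ intertwines the actions at the other corners. This proves (i).

In the same local description, the unitary in (ii) is the flip of the two left factors of $L^2(M)\otimes L^2(M)$. Indeed this flip collects the contracted pair in one copy of $L^2(M)$ and the remaining pair in the other. The classical map is likewise the exchange of the two targets in the pair groupoid. Now apply Lemma 3.6. ∎

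With this normalization $\gamma$ is a bounded bilinear map on $\mathcal K(z)\times\mathcal K(z')$, and $\Phi$ is canonical up to a phase. Define
$$W=\Phi_{z_3,z_4}^{-1}\,\Phi_{z_1,z_2}:\ \mathcal H\otimes\mathcal H\to\mathcal H\otimes\mathcal H .$$

**Proposition 4.2.** *For a suitable choice of its phase, $W_{12}W_{13}W_{23}=W_{23}W_{12}$.*

*Proof.* The following five triples of squares have the same octagon as their sum:
$$\begin{aligned}
\tau_1&=([01|03],[12|13],[23|23]), &\tau_2&=([01|03],[12|12],[13|23]),\\
\tau_3&=([01|02],[12|12],[03|23]), &\tau_4&=([01|01],[02|12],[03|23]),\\
\tau_5&=([01|01],[02|13],[23|23]).
\end{aligned}$$
Each triple contains two adjacent pairs, so it can be glued in two orders. Both orders give the same reduction, with the Haar density of $M^2$ on the fibres. By Proposition 1.3(ii), each triple defines a unitary from $\mathcal H^{\otimes3}$ to the space of the octagon, unique up to a phase.

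The passages $\tau_1\to\tau_2\to\tau_3\to\tau_4$ are $W_{23},W_{13},W_{12}$. The passages $\tau_1\to\tau_5\to\tau_4$ are $W_{12},W_{23}$. So the equation holds up to a phase. Its two sides have degrees 3 and 2 in $W$, so this phase can be absorbed in $W$. ∎

## 5. Manageability and Haar weights

> We prove that $W$ defines a locally compact quantum group. Each identity needed is obtained by comparing two densities on one Lagrangian submanifold.

A multiplicative unitary is *manageable* [Wo2] if there are a positive nonsingular operator $Q$ on $\mathcal H$ and a unitary $\widetilde W$ on $\overline{\mathcal H}\otimes\mathcal H$ such that $W$ commutes with $Q\otimes Q$ and
$$\langle\xi_3\otimes\xi_4,W(\xi_1\otimes\xi_2)\rangle=\langle\bar\xi_1\otimes Q\xi_4,\widetilde W(\bar\xi_3\otimes Q^{-1}\xi_2)\rangle\tag{5.1}$$
whenever the right-hand side is defined.

In that case, by [Wo2, Theorem 1.5], the slices $(\omega\otimes\mathrm{id})W$ and $(\mathrm{id}\otimes\omega)W$ span σ-weakly dense subspaces of von Neumann algebras $\mathcal A$ and $\hat{\mathcal A}$. The formula $\Delta(a)=W(a\otimes1)W^*$ defines a coassociative coproduct on $\mathcal A$, and there is a normal anti-automorphism $\mathsf R$ of $\mathcal A$ which reverses $\Delta$.

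The pair $(\mathcal A,\Delta)$ is a *locally compact quantum group* [KV] if it has left and right invariant normal semifinite faithful weights. Right invariance of $h$ means that $h((\mathrm{id}\otimes\omega)\Delta a)=h(a)\,\omega(1)$ for all normal $\omega\ge0$ and all $a\ge0$ with $h(a)<\infty$.

### 5.1. Manageability

The function $q_z=\prod_ve_v^{z(v)}$ is basic on $P(z)$, by Proposition 3.2, and it does not depend on the framings. For a square, multiplication by $q_z^{-1/4}$ on $\mathcal K$ therefore has the form $Q\otimes1$. We denote it by $Q$ as well. The space $\mathcal T$ is a core for $Q$ and for $Q^{-1}$.

**Proposition 5.1.** *$W$ is manageable, with this $Q$.*

*Proof.* Since $q_{z_1}q_{z_2}=q_{z_1+z_2}=q_{z_3}q_{z_4}$, the unitary $W$ commutes with $Q\otimes Q$.

The hexagon $z_2-z_3=z_4-z_1$ is also a sum of adjacent squares in two ways. Put $\widetilde W=\Phi_{-z_1,z_4}^{-1}\Phi_{-z_3,z_2}$. For $F_i\in\mathcal T(z_i)$ consider the forms
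$$T=\langle\gamma(F_3\otimes F_4),\gamma(F_1\otimes F_2)\rangle,\qquad \widetilde T=\langle\gamma(\bar F_1\otimes F_4),\gamma(\bar F_3\otimes F_2)\rangle .$$
By Proposition 1.3(ii), both quantize the reduction of $P(z_1\cup z_2\cup z_3\cup z_4)$ to a point. Apart from Haar factors, which we omit from now on, their densities are $\ell_{z_1+z_2}$ and $\ell_{z_2-z_3}$. By Lemma 2.1,
$$\frac{\ell_{z_1+z_2}}{\ell_{z_2-z_3}}\doteq\Big(\frac{e_{02}e_{11}}{e_{01}e_{12}}\Big)^{1/2}=\Big(\frac{q_{z_4}}{q_{z_2}}\Big)^{-1/2}.$$
The amplitude in (1.2) is the square root of the density. Hence, for a constant $c$,
$$T(F_1,F_2,F_3,F_4)=c\,\widetilde T(F_1,Q^{-1}F_2,F_3,QF_4).\tag{5.2}$$

Exchange columns 1 and 2 and reverse all orientations. This interchanges $T$ and $\widetilde T$, up to conjugation and phases, and it inverts $q_{z_4}/q_{z_2}$. So (5.2) also holds with a constant of modulus $|c|^{-1}$, and $|c|=1$. We absorb $c$ in $\widetilde W$.

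Both forms are bounded, so (5.2) extends to all vectors in the relevant domains. Take $F_i$ to be $\xi_i$ tensored with a fixed unit vector of $V$, or its conjugate, at each corner. Then (5.2) becomes (5.1). ∎

### 5.2. Haar weights

**Theorem 5.2.** *$(\mathcal A,\Delta)$ is a locally compact quantum group.*

The proof has four steps.

*Step 1.* (Lemma 5.3) Each $k$ in the commutant $\hat{\mathcal A}'$ gives an invariant weight.

*Step 2.* (Lemma 5.4) The algebra $\mathcal A$, and enough of $\hat{\mathcal A}'$, are spanned by convolution operators.

*Step 3.* (Lemma 5.5) Products of these operators satisfy a Hilbert–Schmidt estimate.

*Step 4.* A suitable sum of the weights is faithful and semifinite.

Choose an orthonormal basis $(\epsilon_n)$ of $\mathcal H$ made of bases of the spectral subspaces of $Q$ for the intervals $[2^m,2^{m+1})$. Put $\mathrm{Tr}_Q(b)=\sum_n\langle Q\epsilon_n,bQ\epsilon_n\rangle$ for $b\geq 0$.

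**Lemma 5.3.** *For $k\in\hat{\mathcal A}'$, the normal weight $h_k(a)=\mathrm{Tr}_Q(k^*ak)$ on $\mathcal A$ is right invariant.*

*Proof.* Let $\xi\in\mathrm{Dom}\,Q$ and $\xi'\in\mathcal H$. From (5.1) and the commutation with $Q\otimes Q$,
$$\langle Q\epsilon_n\ot\xi',W(\xi\otimes\epsilon_m)\rangle=\langle\overline{Q\xi}\otimes\xi',\widetilde W(\bar\epsilon_n\otimes\epsilon_m)\rangle .$$
Sum the squared moduli over $n$ and $m$. For $b=|\xi\rangle\langle\xi|$ this gives
$$\mathrm{Tr}_Q\big((\mathrm{id}\otimes\omega_{\xi'})(W(b\otimes1)W^*)\big)=\mathrm{Tr}_Q(b)\,\|\xi'\|^2 .$$
Every $b\ge0$ with $\mathrm{Tr}_Q(b)<\infty$ is a sum of such operators, so the identity holds for it. Take $b=k^*ak$ and use that $k\otimes1$ commutes with $W$ and $W^*$. Finally, every positive normal functional is a sum of vector functionals. ∎

Let a square $z'$ share one side with the square $z$. Then $z+z'$ is $z$ with that side moved. The fibres of the corresponding reduction are parametrized by the position of the old side and its two framings. Give them the density $\rho'_v$ or $\kappa'_v$, for a corner $v$ on that side, times Haar factors.

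The quantization assigns to each $f\in\mathcal T(z')$ a *convolution operator* on $\mathcal T$. It commutes with the actions at the two corners off that side. Choosing the other corner $v$ amounts to multiplying $f$ by a positive basic function. We write $\lambda(f)$, $\hat\lambda(f)$ and $\hat\lambda'(f)$ for convolution along the first row, the second column and the first column, respectively.

Let $U$ be the unitary induced by the half-turn $[01|01]\simeq[10|10]$. It carries convolutions along a side to convolutions along the opposite side.

**Lemma 5.4.** *i) The algebra $\mathcal A\,\bar\otimes\,B(V\otimes\overline V)\otimes1$ is the σ-weakly closed span of a family of bounded operators $\lambda(f)$. Here $B(V\otimes\overline V)$ acts at the corners of the first row. The same holds for $\hat{\mathcal A}$, $\hat\lambda$ and the second column.*

*ii) Each of these two algebras commutes with its conjugate by $U$.*

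*Proof.* (i) Fix $F_1,F_3\in\mathcal T$ and regard $T$ as an operator from $F_2$ to $F_4$. For product vectors $F_1,F_3$ in (3.3), it would be a slice of $W$ tensored with an arbitrary product of rank one operators at the first row. Since $T$ is bounded and $\mathcal T$ is dense, these operators span the stated algebra σ-weakly.

We have $z_3+[01|12]=z_1$ and $[01|12]+z_2=z_4$. So the reduction underlying $T$ can be performed in three stages: remove column 0 from $z_1-z_3$, then remove row 1, then pair with $z_4$. The ratio
$$\ell_{z_1+z_2}/\ell_{z_4}\doteq(e_{00}e_{10}e_{11}/e_{01})^{1/2}$$
involves only points of rows 0 and 1. Divided by $\rho'_{12}$, it is thus a fibre density for the first stage, by Proposition 3.2(iv). Hence $T\doteq\langle F_4,\lambda(f)F_2\rangle$, where $f\in\mathcal T$ is the image of $F_1\otimes\bar F_3$ under that stage.

For $\hat{\mathcal A}$ one argues in the same way. The ratio is now $\ell_{z_1+z_2}/\ell_{z_3}\doteq(e_{02}e_{21}e_{22}/e_{01})^{1/2}$, which involves only columns 1 and 2.

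(ii) Moving two opposite sides in either order gives the same reduction and the same density. So $bb'=c\,b'b$ for convolutions $b,b'$ along opposite sides, with a universal constant $c$. By (i), this extends to the two algebras. They contain 1, so $c=1$. ∎

Multiplication by $\chi^{is}$ on $L^2(M)$ induces the automorphisms $\pi(m)\mapsto\chi(m)^{is}\pi(m)$ of $B(V)$. They are implemented by a one-parameter unitary group. Let $\upsilon\in V$ be an entire unit vector for this group, and put $\phi(m)=\langle\pi(m)\upsilon,\upsilon\rangle$. By (3.2), the map $s\mapsto\chi^{is}\phi$ extends to an entire $L^2$-valued function. Thus
$$\chi^s\phi\in L^2(M)\qquad\text{for all real }s.\tag{5.3}$$
Let $\iota:\mathcal H\to\mathcal K$ be the isometry which tensors with $\upsilon$ or $\bar\upsilon$ at each corner.

**Lemma 5.5.** *Let $\lambda(f)$ and $\hat\lambda'(f')$ be bounded. Put $c=\iota^*\lambda(f)\iota$ and $k=\iota^*\hat\lambda'(f')\iota$. Then $ckQ$ is Hilbert–Schmidt.*

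*Proof.* Place a test vector $F$ on $[12|12]$, $f'$ on $[12|01]$, $f$ on $[01|02]$, and a test vector $F'$ on $[02|02]$. We may use the fibre densities $\kappa'_{11}$ for $\hat\lambda'$ and $\rho'_{12}$ for $\lambda$. The form $\langle F',\lambda(f)\hat\lambda'(f')QF\rangle$ then has density
$$(e_{00}e_{02}e_{20}e_{22})^{1/2}\,\rho'_{12}\,\kappa'_{11}\Big(\frac{e_{12}e_{21}}{e_{11}e_{22}}\Big)^{1/2}.$$

The squares of $f$ and $f'$ are adjacent at $10$, and those of $F'$ and $\bar F$ are adjacent at $22$. The form $\langle\gamma(F'\otimes\bar F),\gamma(f\otimes f')\rangle$ quantizes the same reduction, with density $(e_{00}e_{02}e_{11}e_{12}e_{20}e_{21})^{1/2}$. The ratio of the two densities is
$$\rho'_{12}/\rho'_{11}=\varepsilon^2\varepsilon'^2,\qquad \varepsilon=(\rho'_{12}/\rho'_{10})^{1/2},\qquad\varepsilon'=(\rho'_{10}/\rho'_{11})^{1/2}.$$
Here $\varepsilon$ and $\varepsilon'$ are basic functions on the squares of $f$ and $f'$. Therefore
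$$\langle F',\lambda(f)\hat\lambda'(f')QF\rangle\doteq\langle\gamma(F'\otimes\bar F),\gamma(\varepsilon f\otimes\varepsilon'f')\rangle .$$
By Proposition 4.1, $\lambda(f)\hat\lambda'(f')Q$ is thus the identity at the corner $22$ tensored with a Hilbert–Schmidt operator. Writing $\|\cdot\|_{2}$ for the norm of that operator,
$$\|\lambda(f)\hat\lambda'(f')Q\|_2\doteq\|\gamma(\varepsilon f\otimes\varepsilon'f')\| .$$

The only corner on which both convolutions act is $v=10$. By Proposition 1.3(i), $\lambda(f)\pi_v(m)=\lambda(\pi_v(m)^{-1}f)$. Under the action at $v$, the function $\varepsilon$ is multiplied by a real power of $\chi$. So for some real $s$,
$$n(m):=\|\lambda(f)\pi_v(m)\hat\lambda'(f')Q\|_2\doteq\chi(m)^s\,\|\gamma(\pi_v(m)^{-1}(\varepsilon f)\otimes\varepsilon'f')\| .$$
By Schur orthogonality the last norm is square integrable on $M$. With (5.3) and the Cauchy–Schwarz inequality we obtain $\int|\phi(m)|\,n(m)\,dm<\infty$.

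Again by Schur orthogonality, $\int\phi(m)\pi_v(m)\,dm$ converges weakly to the projection $\mathsf p$ onto $\upsilon$ at the corner $v$. Hence $\|\lambda(f)\,\mathsf p\,\hat\lambda'(f')Q\|_2<\infty$. The compression of this operator by $\iota$ is $ckQ$. ∎

*Proof of Theorem 5.2.* By Lemma 5.4(i) and separability, there are operators $c_m\in\mathcal A$ as in Lemma 5.5 whose span is σ-weakly dense in $\mathcal A$. Conjugating the family $\hat\lambda(f)$ by $U$ and compressing gives operators $k_n$ as in Lemma 5.5. They lie in $\hat{\mathcal A}'$ by Lemma 5.4(ii), and the σ-weak closure of their span contains 1.

By Lemma 5.5 every $h_{k_n}(c_m^*c_m)$ is finite. Choose $\alpha_n>0$ with $\alpha_nh_{k_n}(c_m^*c_m)\le2^{-n}$ for $m\le n$, and put
$$h=\sum_n\alpha_nh_{k_n}.$$
This weight is normal and right invariant. It is semifinite, because $h(c_m^*c_m)<\infty$ for all $m$. If $h(a)=0$, then $a^{1/2}k_n=0$ for all $n$, so $a=0$. Finally, $h\circ\mathsf R$ is left invariant. ∎

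## 6. The classical limit

> We identify the limit of the quantum groups just constructed. We then verify the hypotheses for several natural classes of Poisson groups.

Let $\mathcal A_\hbar$ act on $\mathcal K$ through (3.3). Write $\mathbb W_\hbar$ for $W_\hbar\otimes1$ on $\mathcal K\otimes\mathcal K$. Functions on $G$ are regarded as functions on $P=\mathcal S\times M^4$ by means of $t$.

**Theorem 6.1.** *Let $G$ be a 1-connected complete Poisson group whose double has no simple ideal. For every $\hbar>0$, $W_\hbar$ is a manageable multiplicative unitary and $(\mathcal A_\hbar,\Delta_\hbar)$ is a locally compact quantum group. As $\hbar\to0$:*

*i) $\mathbb W_\hbar$ quantizes $w\times\mathrm{id}$.*

*ii) Every $f\in C_c^\infty(G)$ is the symbol of a bounded family $a_f\in\mathcal A_\hbar$. The families*
$$a_fa_{f'},\qquad\tfrac i\hbar[a_f,a_{f'}],\qquad\Delta_\hbar(a_f)$$
*have the symbols $ff'$, $\{f,f'\}_G$ and $(g,g')\mapsto f(gg')$.*

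*iii) Conversely, if a bounded family in $\mathcal A_\hbar$ has a symbol, that symbol is a function on $G$.*

*Proof.* The first assertion is Propositions 4.2 and 5.1 together with Theorem 5.2.

(i) Apply Proposition 4.1(ii) to $(z_1,z_2)$ and to $(z_3,z_4)$. It follows that $W$, tensored with a certain sign-preserving permutation of the eight corner factors, quantizes $w$ times the same permutation of the framings. Such permutations are generated by exchanges between corners of different squares. Now use Lemma 3.6.

(ii) For $g\in G$, let $1_g\in P$ be the square with two equal rows, edge $g$ and trivial framings. The map $g\mapsto 1_g$ is a closed embedding, so there is $B\in\Psi(P)$ with $\sigma(B)(1_g)=f(g)$. Let $\omega_\hbar$ be a coherent state at $1_e$, and put
$$a_f=(\omega_\hbar\otimes\mathrm{id})\big(\mathbb W(B\otimes1)\mathbb W^*\big).$$
This family is bounded. It lies in $\mathcal A_\hbar$, because $\mathbb W\in B(\mathcal K)\,\bar\otimes\,\mathcal A_\hbar$.

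By (i), $\mathbb W(B\otimes1)\mathbb W^*$ has symbol $\sigma(B)\circ\mathrm{pr}_1\circ(w^{-1}\times\mathrm{id})$. Slicing with a coherent state evaluates a symbol at the centre of the state. When the square $z_3$ is trivial, rows 0 and 1 coincide and so do columns 0 and 1. The square $z_1$ is then $1_g$ with $g=t(z_4)$. So $a_f$ has symbol $f\circ t$.

The product and the commutator follow from Subsection 1.3, since $t$ is Poisson. The coproduct follows from (i) and (2.2).

(iii) The family commutes with the corner actions, so its symbol $F$ is a function on $\mathcal S$. By Lemma 5.4 it also commutes with all $Ua_fU^*$. So $F$ Poisson commutes with all functions of the edge on the second row. The Hamiltonian vector fields of these functions span $\ker dt$, as the proof of Lemma 2.1 shows. The fibres of $t$ are connected, so $F$ factors through $t$. ∎

**Remark.** The dual quantum group is $\hat{\mathcal A}_\hbar$, with coproduct $b\mapsto W^*(1\otimes b)W$ [SW]. The same argument, applied to the edge on the second column, shows that its classical limit is the other side group $H$ of $\mathcal S$. So the duality of the two sides of the symplectic double groupoid is the limit of the duality of locally compact quantum groups.

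### 6.1. The case of nilpotent, solvable, complex and unimodular Poisson groups

A complex Poisson group is regarded as a real one by taking the real part of the pairing on its double.

**Corollary 6.2.** *Theorem 6.1 applies to a 1-connected Poisson group $G$ in each of the following cases:*

*i) $G$ is complete and nilpotent;*

*ii) $G$ is complete, and $G$ and $H$ are solvable;*

*iii) $G$ is a complete complex Poisson group;*

*iv) $G$ and $H$ are unimodular. In this case $G$ is automatically complete, and $Q=1$.*

*Proof.* Suppose that $\mathfrak s\subset\mathfrak d$ is a simple ideal. Then $\mathfrak d=\mathfrak s\oplus\mathfrak s^\perp$. The projections $\mathfrak c_1,\mathfrak c_2$ of $\mathfrak g,\mathfrak h$ to $\mathfrak s$ are coisotropic subalgebras, so they have at least half the dimension of $\mathfrak s$.

(i) Since $\mathfrak d/\mathfrak g\simeq\mathfrak g^*$, the algebra $\mathfrak g$ acts nilpotently on $\mathfrak d$. So $\mathfrak c_1$ lies in the nilradical of a Borel subalgebra of $\mathfrak s_{\mathbb C}$, whose dimension is too small.

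(ii) The algebraic hull of $\mathfrak c_i$ is solvable and too large to be a torus. It thus has a nontrivial unipotent radical, and so $\mathfrak c_i$ lies in a proper parabolic subalgebra $\mathfrak p_i$ [BT]. For some $x\in D$, the algebras $\mathfrak p_1$ and $\mathrm{Ad}_x\mathfrak p_2$ contain the same minimal parabolic subalgebra. Their sum then misses the lowest restricted root space. This contradicts $\mathfrak g+\mathrm{Ad}_x\mathfrak h=\mathfrak d$.

For (iii) and (iv), let $s_{\mathfrak g},s_{\mathfrak h}$ be the pure spinors of $\mathfrak g,\mathfrak h$ in the spin module of $\mathfrak d$, taken over $\mathbb C$ in case (iii). The matrix coefficient $\theta(x)=(s_{\mathfrak g},x\,s_{\mathfrak h})$ is nonzero iff $\mathfrak g+\mathrm{Ad}_x\mathfrak h=\mathfrak d$. By Kostant's theorem [Ko], the spin module restricts on $\mathfrak s$ to a multiple of the irreducible module whose highest weight is half the sum of the positive roots. This module has no invariants. So $\theta$ cannot be a nonzero constant on the subgroup of $\mathfrak s$.

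In case (iii), $\theta$ restricts to a regular function without zeros on a complex simple group. Such a function is constant, a contradiction.

In case (iv), $\mathfrak g$ and $\mathfrak h$ act on their pure spinors by half their modular characters, hence trivially. So $\theta$ is constant on the open set $GH$, and by analyticity on $D$. This gives both completeness and the absence of simple ideals. Finally $q_z=1$, since $\delta_G=\delta_H=1$. ∎

**Example 6.3.** The double of a triangular Lie bialgebra, or of a cocycle bicrossed product of Lie algebras, has a Lagrangian ideal. The following six-dimensional Poisson group belongs to neither class. It is a continuous relative of the Hopf algebras in [Ni].

Let $\mathfrak a=\mathbb H\oplus\mathbb H$ with the form $|x|^2-|y|^2$. Let $\mathbb R^2$ act by left multiplication by $\mathbf i$ on the two summands separately. Form $\mathfrak d=\mathbb R^2\oplus\mathfrak a\oplus(\mathbb R^2)^*$, whose only nonzero brackets are $[X,a]=Xa$ and $[a,a'](X)=\langle Xa,a'\rangle$. Writing ${}^\circ$ for annihilators, put
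$$\mathfrak g=\mathbb R(1,1)\oplus\{(x,x)\}\oplus(1,1)^\circ,\qquad \mathfrak h=\mathbb R(1,-1)\oplus\{(x,\mathbf jx)\}\oplus(1,-1)^\circ .$$
These are complementary unimodular Lagrangian subalgebras, so Corollary 6.2(iv) applies. A Lagrangian ideal of $\mathfrak d$ would induce an $\mathbb R^2$-invariant Lagrangian subspace of $\mathfrak a$. There is none, since the two summands are definite and have no common weight.
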